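\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{\bf Complex and $p$-adic branching laws for $GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
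\maketitle

\begin{abstract}
For arbitrary irreducible admissible representations $\pi$ of $GL(n+1,\C)$ and $\pi'$ of $GL(n,\C)$, we decide whether $\pi'$ is a quotient of $\pi$. We prove that the multiplicity equals that of an explicit pair of irreducible representations of $p$-adic groups $GL(m)$ and $GL(m-1)$, for which a combinatorial criterion is known. The higher Ext groups agree as well.
\end{abstract}

\centerline{\bf Introduction}
\medskip

Let $n\geq 1$ and place $GL(n)$ in the upper left corner of $GL(n+1)$. Over a local field of characteristic $0$, an irreducible representation of $GL(n)$ occurs at most once as a quotient of an irreducible representation of $GL(n+1)$. This was proved in \cite{AGRS} for $p$-adic fields and in \cite{AG,SZ} for $\mathbb R$ and $\C$. The harder problem, raised in \cite{AGRS}, is to decide when it does occur. We solve it over $\C$, for all irreducible representations, by showing that it is a special case of the $p$-adic problem.

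Representations of complex groups are Casselman--Wallach representations, and maps between them are continuous. Normalized parabolic induction is written $\times$. For $p,q\in\C$ with $p-q\in\Z$ put $\chi_{p,q}(z)=z^p\bar z^q$. The irreducible representations of $GL(d,\C)$ are indexed by multisets $\fa$ of $d$ such pairs: $L(\fa)$ is the unique irreducible quotient of
\[\chi_{p_1,q_1}\times\dots\times\chi_{p_d,q_d},\qquad \re(p_1+q_1)\geq\dots\geq\re(p_d+q_d).\]
Let $F$ be a $p$-adic field whose residue field has $\kappa$ elements. Write $\St[a,b]$ for the twisted Steinberg representation of $GL(b-a+1,F)$ with cuspidal support $|\cdot|^a,\dots,|\cdot|^b$. For a large integer $N$, let $L_F(\fa)$ be the unique irreducible quotient of
\[\St[p_1-N,q_1+N]\times\dots\times\St[p_d-N,q_d+N].\]

Fix $\fa$ with $n+1$ pairs and $\fa'$ with $n$ pairs, and let $\Sigma$ be the set of all their entries. Choose $N$ and $F$ so that
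\[N\geq(2n+1)\max_{x\in\Sigma}|\re x|+1,\qquad \operatorname{Im}(x-y)\notin\frac{2\pi}{\log\kappa}(\Z\setminus\{0\})\quad(x,y\in\Sigma).\tag{$*$}\]
The second condition is empty if the entries are real. In general it excludes only those $\kappa$ which lie in finitely many geometric progressions. Then $L_F(\fa)$ and $L_F(\fa')$ are representations of groups $GL(m,F)$ and $GL(m',F)$ with $m-m'\geq3$. Let $\rho$ be any irreducible supercuspidal representation of $GL(m-m'-1,F)$. The representation $L_F(\fa')\times\rho$ is irreducible.

\medskip\noindent{\bf Theorem 1:} {\sl We have
\[\dim\Hom_{GL(n,\C)}\bigl(L(\fa),L(\fa')\bigr)=\dim\Hom_{GL(m-1,F)}\bigl(L_F(\fa),L_F(\fa')\times\rho\bigr).\]
The same equality holds for every $\Ext^i$, taken on the left between the Harish-Chandra modules in the category of $(\mathfrak{gl}(n,\C),U(n))$-modules, and on the right in the category of smooth representations.}
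\medskip

Chan \cite{C3} has shown that the $\Hom$ space on the right is non zero exactly when the pair is {\it relevant}, a combinatorial condition on the two multisegments expressed through left and right derivatives. An algorithm which tests it is given in \cite{Pa}. Thus Theorem 1 gives the whole branching law:

\medskip\noindent{\bf Corollary:} {\sl $L(\fa')$ is a quotient of $L(\fa)$ if and only if $(L_F(\fa),L_F(\fa')\times\rho)$ is relevant in the sense of \cite{C3}.}
\medskip

Put $G=GL(n+1,\C)\times GL(n,\C)$ and $K=U(n+1)\times U(n)$. Let $H$ be the diagonal $GL(n,\C)$ and $K_H=K\cap H$. Similarly put $G_F=GL(m,F)\times GL(m-1,F)$, with diagonal subgroup $H_F=GL(m-1,F)$. For a Harish-Chandra module $X$ of $G$, let $X^\infty$ be its Casselman--Wallach globalization and $H_i(X)=H_i(\operatorname{Lie}H,K_H;X)$ its relative Lie algebra homology. We deduce Theorem 1 from a statement about functors.

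\medskip\noindent{\bf Theorem 2:} {\sl Consider the Harish-Chandra modules $X$ of $G$ with the same infinitesimal character as $L(\fa)\boxtimes L(\fa')^\vee$. The exact functor $\Lambda$ of section 1, from these modules to smooth representations of $G_F$, admits natural isomorphisms
\[\Hom_H(X^\infty,\C)\simeq\Hom_{H_F}(\Lambda X,\C),\qquad H_i(X)\simeq H_i(H_F,\Lambda X)\quad(i\geq0).\]}

Here is the plan. In section 1 we construct $\Lambda$ by Schur--Weyl duality and compute it on irreducible modules. The groups $H$ and $H_F$ have different ranks, and we do not relate their invariant forms directly. We compare both with Whittaker models.

In section 2 we replace $X$ by projective modules, deformed over a power series ring $R$. They are filtered by families of standard modules. In section 3 we count their invariant forms, on the complex side by invariant theory and on the $p$-adic side by a theorem of Chan on standard modules.

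In section 4 Rankin--Selberg integrals map the coinvariants to the Whittaker module tensored with the fraction field of $R$. The count shows that the coinvariants are free and that this map is injective. Its image is therefore determined in codimension one, where it can be read from the poles of local $L$-factors. The decisive point is that these poles are the same for two characters of $\C^\times$ and for the two corresponding Steinberg representations. Section 5 concludes. The published results on which we rely are stated in an Appendix.

Some comments are in order. Theorem 1 derives multiplicity one over $\C$ from the $p$-adic theorem of \cite{AGRS}. It can also be read from right to left. For instance, complex conjugation shows that for large $N$ the $p$-adic $\Ext$ groups keep their dimensions when every segment $[p-N,q+N]$ is replaced by $[q-N,p+N]$.

Take $n=1$, with $p_1-p_2$ and $q_1-q_2$ positive integers, so that $L(\fa)$ is finite dimensional. Its quotients are the $\chi_{p',q'}$ with
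\[p'\in\{p_2+\tfrac12,\dots,p_1-\tfrac12\},\qquad q'\in\{q_2+\tfrac12,\dots,q_1-\tfrac12\}.\]
By Theorem 1 the same conditions decide whether $\St[p'-N,q'+N]\times\rho$ is a quotient of the ladder representation $L_F(\fa)$.

The generic case of the branching problem is settled by Rankin--Selberg theory \cite{JPSS,J}. For representations of Arthur type the answer was conjectured in \cite{GGP} and proved in \cite{C1} over $p$-adic fields. For $\mathbb R$ and $\C$ see \cite{CC} and the references there. Principal series are studied in \cite{Fr}, and orthogonal groups of real rank one in \cite{KS}. I know of no earlier archimedean criterion valid for all irreducible representations and all $n$. The study of $\Ext$ groups in this context was proposed by Prasad \cite{Pr}.

The functor underlying $\Lambda$ is due to Chan and Wong \cite{CW}, following Arakawa--Suzuki \cite{AS} and Ciubotaru--Trapa \cite{CT}. The two lemmas of section 1 are essentially theirs; we include proofs because we need families. What is new is the compatibility with restriction to the subgroup. The projective modules come from Bernstein--Gelfand \cite{BG}, and the method of deforming them and arguing in codimension one from Soergel \cite{So} and Andersen--Jantzen--Soergel \cite{AJS}.

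We obtain nothing over $\mathbb R$, or for orthogonal and unitary groups. For $GL(n,\mathbb R)$ the proof of Lemma \ref{cofree} already breaks down, because the null cone of $O(2)$ in symmetric $3\times3$ matrices is too large.

\section{Theorem 2 implies Theorem 1}

For $GL(d,\C)$, the complexified Lie algebra is the sum of a holomorphic and an antiholomorphic copy of $\mathfrak{gl}(d)$, with matrix units $E^L_{uv}$ and $E^R_{uv}$. The complexified Lie algebra of $U(d)$ is spanned by the $E^L_{uv}-E^R_{vu}$.

The degenerate affine Hecke algebra $\HH_m$ is generated by the symmetric group $S_m$ and commuting elements $y_1,\dots,y_m$. Writing $s_j=(j,j+1)$, the relations are $y_{j+1}=s_jy_js_j+s_j$ and $s_jy_i=y_is_j$ for $i\neq j,j+1$. Let $A$ be a finite dimensional local $\C$-algebra. If $a,b\in A$ and $l=b-a+1$ is a positive integer, let $\epsilon[a,b]$ be $A$ with $S_l$ acting trivially and $y_j$ acting by $a+j-1$. It is an $\HH_l$-module.

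Let $V=\C^d$ be the holomorphic standard representation and $\eta=\chi_{-N-1/2,\,N+1/2}\circ\det$. For a Harish-Chandra module $X$ of $GL(d,\C)$ put
\[\Gamma_m(X)=(X\otimes\eta\otimes V^{\otimes m})^{U(d)}.\]
The permutations of the factors $V$ and the operators
\[y_j=\sum_{u,v}E^L_{uv}\big|_{X\otimes\eta}\otimes E_{vu}^{(j)}+\sum_{i<j}(i,j)+\frac d2\]
make this a finite dimensional $\HH_m$-module \cite{AS}. Here $E^{(j)}_{vu}$ acts on the $j$-th factor $V$. The functor $\Gamma_m$ is exact.

\begin{lemma}\label{gamma}
Let $a_c,b_c\in A$ for $1\leq c\leq d$. Suppose that the $l_c=b_c-a_c+2N+1$ are positive integers with sum $m$. Then, $A$-linearly,
\[\Gamma_m(\chi_{a_1,b_1}\times\dots\times\chi_{a_d,b_d})\simeq\HH_m\otimes_{\HH_{l_1}\otimes\dots\otimes\HH_{l_d}}\bigotimes_{c}\epsilon[a_c-N,b_c+N],\]
the last tensor product being taken over $A$.
\end{lemma}
\pf An element of the left side is a function $f$ on $GL(d,\C)$ with values in $A\otimes V^{\otimes m}$. It transforms on the left under the upper triangular subgroup by the normalized character twisted by $\eta$, and $f(gk)=k^{-1}f(g)$ for $k\in U(d)$. The map $f\mapsto f(1)$ identifies these functions with the space of weight $(l_1,\dots,l_d)$ in $A\otimes V^{\otimes m}$.

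If $u<v$ then $(E^L_{uv}f)(1)=0$. If $u=v$ then $(E^L_{uu}f)(1)=(a_u-N+\frac d2-u)f(1)$. If $u>v$ then $(E^R_{vu}f)(1)=0$, and $U(d)$-invariance gives $(E^L_{uv}f)(1)=-E_{uv}f(1)$, where $E_{uv}$ acts on all of $V^{\otimes m}$. For $w=e_{c_1}\otimes\dots\otimes e_{c_m}$ we obtain
\[y_jw=(a_{c_j}-N)w+\sum_{i<j}(i,j)w-\sum_{i:\,c_i<c_j}(i,j)w.\]
So $e_1^{\otimes l_1}\otimes\dots\otimes e_d^{\otimes l_d}$ spans over $A$ a copy of $\bigotimes_c\epsilon[a_c-N,b_c+N]$. It generates the weight space under $S_m$, and the dimensions of the two sides agree. \qed

We return to $G$. Write $a=(a_1,\dots,a_{n+1};a'_1,\dots,a'_n)$, and likewise $b$. Let $I(a,b)$ be the principal series of $G$ induced from the characters $\chi_{a_i,b_i}$ and $\chi_{a'_j,b'_j}$. Its infinitesimal character is $(a,b)$, modulo $\mathfrak S=S_{n+1}\times S_n$ in each variable. Let $(\lambda,\mu)$ be the infinitesimal character of $L(\fa)\boxtimes L(\fa')^\vee$. We order $\mu$ so that its real parts decrease (weakly) in each of the two blocks.

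Let $X$ have generalized infinitesimal character $(\lambda,\mu)$. Apply $\Gamma_m$ for the first factor of $G$. For the second factor, twist the action by complex conjugation and apply $\Gamma_{m'}$. We get a module over $\HH_m\otimes\HH_{m'}$. By Lemma \ref{gamma} and $(*)$, Theorem \ref{hecke} turns it into a representation of $GL(m,F)\times GL(m',F)$. Finally, induce the second factor together with $\rho^\vee$ to $GL(m-1,F)$. The result is $\Lambda X$, and $\Lambda$ is exact. The computation of Lemma \ref{gamma}, made for both factors, gives
\begin{equation}\label{LI}
\Lambda I(a,b)\simeq\Bigl(\prod_i\St[a_i-N,b_i+N]\Bigr)\boxtimes\Bigl(\prod_j\St[b'_j-N,a'_j+N]\times\rho^\vee\Bigr),
\end{equation}
where the products are parabolic inductions. This holds also with coefficients in $A$.

Call a representation {\it standard} if it is isomorphic to a product of essentially square integrable representations with decreasing real exponents. Over $\C$ these factors are characters. Since $\rho^\vee$ commutes with Steinberg factors, $\Lambda$ takes standard modules to standard modules.

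\begin{lemma}
If $I$ is standard, $\Lambda$ takes the Langlands quotient of $I$ to the Langlands quotient of $\Lambda I$.
\end{lemma}
\pf The quotient $L$ of $I$ embeds in the product $I'$ taken in the reverse order. So $\Lambda L$ is a quotient of $\Lambda I$ and a submodule of $\Lambda I'$. The Langlands quotient of $\Lambda I$ is its only irreducible quotient, occurs in it once, and is the only irreducible submodule of $\Lambda I'$. Hence $\Lambda L$ is this representation or $0$. On both sides the standard modules form a basis of the Grothendieck group, and by \eqref{LI} distinct ones have distinct images. Thus $\Lambda$ is injective on the Grothendieck group, and $\Lambda L\neq0$. \qed

The parameters of $L(\fa')^\vee$ are the $(-p'_j,-q'_j)$, and $\St[-q'-N,-p'+N]$ is the contragredient of $\St[p'-N,q'+N]$. Therefore
\[\Lambda\bigl(L(\fa)\boxtimes L(\fa')^\vee\bigr)=L_F(\fa)\boxtimes(L_F(\fa')\times\rho)^\vee.\]
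On either side, $\Hom(\pi,\pi')$ is the space of invariant forms on $\pi\boxtimes\pi'^\vee$, and $\Ext^i(\pi,\pi')$ is dual to its $i$-th homology. So Theorem 2 implies Theorem 1.

\section{Reduction to projective families}

Let $\fg$ and $\fh$ be the Lie algebras of the complex groups $G$ and $H$. The complexified Lie algebra of $G$ as a real group is $\fg_L\oplus\fg_R=\fg_R\oplus\fk$, where $\fk$ is that of $K$. Let $\cU$ be its enveloping algebra. Identify the centers $\cZ_L$ and $\cZ_R$ of $\cU(\fg_L)$ and $\cU(\fg_R)$ with $\mathfrak S$-invariant polynomials. Put
\[R=\C[[t]],\qquad t=(t_1,\dots,t_{n+1};t'_1,\dots,t'_n),\]
and let $\fm$ be the maximal ideal.

A {\it family} is a $(\fg_L\oplus\fg_R,K)$-module $X$ with a commuting action of $R$, such that:
\begin{itemize}
\item $X$ is finitely generated over $\cU\otimes R$;
\item its $K$-isotypic components are finitely generated over $R$;
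\item each $\zeta\in\cZ_R$ acts by $\zeta(\mu+t)$.
\end{itemize}
Then the $X/\fm^kX$ are Harish-Chandra modules. Put $\overline X=X/\fm X$. The algebra $\cZ_L\otimes R$ acts through a finite $R$-algebra. So $X$ is a direct sum according to the generalized characters of $\cZ_L$ on $\overline X$; let $X^\lambda$ be the summand for $\lambda$.

Let $\cA$ be the abelian category of families $X=X^\lambda$ killed by a power of $\fm$. It contains the modules of Theorem 2, with $\fm$ acting by $0$. We shall prove that Theorem on all of $\cA$.

For $\gamma\in\Z^{2n+1}$ let $\Delta_\gamma$ be the module of $K$-finite vectors of $I(\mu+\gamma+t,\mu+t)$. It is a family, by Nakayama's lemma applied to each $K$-type, and it is free over $R$.

\begin{lemma}\label{std}
The module $\overline\Delta_\gamma$ is standard. If $\mu+\gamma\in\mathfrak S\lambda$, so is $\Lambda\overline\Delta_\gamma$.
\end{lemma}
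\pf We sort the factors by exchanging neighbours. Each exchange concerns $\chi_{a_1,b_1}\times\chi_{a_2,b_2}$ with $\re b_1\geq\re b_2$ and $\re(a_1+b_1)<\re(a_2+b_2)$, hence with $\re a_1<\re a_2$. This representation of $GL(2,\C)$ is irreducible, since reducibility requires $a_1-a_2$ and $b_1-b_2$ to be non zero integers of the same sign. So the exchange does not change the isomorphism class. The second assertion follows from the first. \qed

Call a family {\it filtered} if it has a finite filtration with quotients $\gr_\gamma X=\Delta_\gamma^{\oplus r_\gamma}$, each $\gamma$ occurring in only one step. Its {\it rank} is $\sum r_\gamma$. If $X$ is filtered, so is $X^\lambda$.

For a finite dimensional representation $\tau$ of $K$, let $\tau_L$ be its holomorphic extension to $G$, and put
\[Q_\tau=\cU\otimes_{\cU(\fk)}\tau=\cU(\fg_R)\otimes\tau,\qquad P_\tau=Q_\tau\otimes_{\cZ_R}R.\]
For every family $X$ we have $\Hom(P_\tau,X)=\Hom_K(\tau,X)$. So the $P_\tau$ are projective, and every $X\in\cA$ has a presentation
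\begin{equation}\label{pres}
P_{\tau_1}^\lambda\longrightarrow P_{\tau_0}^\lambda\longrightarrow X\longrightarrow0.
\end{equation}

\begin{lemma}\label{proj}
The family $P_\tau$ is filtered, of rank $\dim\tau$.
\end{lemma}
\pf First let $\tau$ be trivial. The spherical vector gives a map $P_1\to\Delta_0$. It is onto modulo $\fm$, because $\re\mu$ is dominant and the spherical vector is then cyclic \cite{K2}. By \cite{K1}, $\cU(\fg_R)$ is free over $\cZ_R$, and each $K$-type occurs with multiplicity the dimension of its zero weight space. The multiplicities in $\Delta_0$ are the same. So $P_1\simeq\Delta_0$.

In general $P_\tau\simeq\tau_L\otimes P_1\simeq\tau_L\otimes\Delta_0$, as $\fg_R$ acts trivially on $\tau_L$. Filter $\tau_L$ by its weights $\gamma$, as a module over the Borel subgroup. \qed

Put $\delta=\prod_{i<j}(t_i-t_j)\prod_{i<j}(t'_i-t'_j)$.

\begin{lemma}\label{split}
For a filtered family $X$ there are $e\geq0$ and morphisms $\alpha:X\to\gr X$ and $\beta:\gr X\to X$ with $\alpha\beta=\delta^e$ and $\beta\alpha=\delta^e$.
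\end{lemma}
\pf An element $\zeta\in\cZ_L$ acts on $\Delta_\gamma$ by $\zeta(\mu+\gamma+t)$. Let $\gamma\neq\gamma'$. If $\mu+\gamma+t$ and $\mu+\gamma'+t$ are conjugate under $\mathfrak S$, then $t$ lies on one of finitely many hyperplanes $t_i-t_j=c$ or $t'_i-t'_j=c$. Those with $c\ne0$ are defined by units of $R$. By the Nullstellensatz, the ideal of $R$ generated by the differences $\zeta(\mu+\gamma+t)-\zeta(\mu+\gamma'+t)$ contains a power of $\delta$. Hence $X[\delta^{-1}]$ is the direct sum of its eigenspaces for $\cZ_L$, and is isomorphic to $\gr X[\delta^{-1}]$. Both families are finitely generated and free over $R$, so we may clear denominators in this isomorphism and in its inverse. \qed

Let $T$ be a right exact $\C$-linear functor with finite dimensional values, defined on families killed by a power of $\fm$. We extend it by $T(X)=\varprojlim T(X/\fm^kX)$. This is a finitely generated $R$-module, and $T(X)/\fm^kT(X)=T(X/\fm^kX)$.

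Let $W$ be the Whittaker functor of Theorem \ref{RS}, and put $W_\C(X)=W(X^\infty)$ and $W_F(X)=W(\Lambda X)$. Both are exact. Expanding Jacquet's integrals in $t$ gives a surjection from the value of either functor on $\Delta_\gamma/\fm^k\Delta_\gamma$ to $R/\fm^k$, and it is bijective by a count of dimensions. So on a filtered family of rank $r$ each functor is free of rank $r$. Here and below, any statement involving $F$ is restricted to families with $X=X^\lambda$.

\begin{lemma}\label{whit}
The functors $W_\C$ and $W_F$ on $\cA$ are isomorphic.
\end{lemma}
\pf Both have dimension $1$ on standard modules, and these span the Grothendieck group. So they have the same dimension on each simple object $L$. Since $R$ is complete, $L$ has a projective cover $P_L$, a summand of some $P^\lambda_\tau$. Let $T$ be either functor. Lifting a basis of each $T(L)$ to $T(P_L)$ defines a morphism
\[\bigoplus_L\Hom(P_L,\,\cdot\,)^{\oplus\dim T(L)}\longrightarrow T.\]
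It is a morphism of exact functors which is bijective on simple objects, hence an isomorphism. \qed

The isomorphism is natural, so it commutes with the actions of $R$ and $\cZ_L$.

\section{Counting the invariant forms}

The flatness used in the next lemma is well known; see \cite{CE}.

\begin{lemma}\label{cofree}
For a finite dimensional algebraic representation $\tau$ of $H$, the module $(S(\fg/\fh)\otimes\tau)^H$ is free of rank $\dim\tau$ over $S(\fg)^G$.
\end{lemma}
\pf We have $S(\fg/\fh)=\C[\fh^\perp]$. The space $\fh^\perp$ consists of the pairs $(M,-M_0)$, where $M\in\mathfrak{gl}(n+1)$ and $M_0$ is its upper left $n\times n$ block. The algebra $S(\fg)^G$ is generated by the $2n+1$ coefficients of the two characteristic polynomials.

The common zeros of these coefficients are the nilpotent elements of $\fh^\perp$. They form the image of the union of the conormal bundles to the $H$-orbits on the flag variety of $G$. There are finitely many orbits, because $G/H$ is spherical. So this set has dimension at most $n^2=(n+1)^2-(2n+1)$. The coefficients therefore form a regular sequence, and $\C[\fh^\perp]$ is free over $S(\fg)^G$. Our module is a graded direct summand of a free module, hence free.

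In a generic fiber we can diagonalize $M_0$. The characteristic polynomial of $M$ then determines the corner entry and the products $M_{i,n+1}M_{n+1,i}$, which are non zero. So the fiber is one free $H$-orbit, and the rank is $\dim(\C[H]\otimes\tau)^H=\dim\tau$. \qed

\begin{proposition}\label{countC}
We have $\dim H_0(\overline P_\tau)=\dim\tau$, and $H_i(\overline P_\tau)=0$ for $i>0$.
\end{proposition}
\pf The complexified Lie algebra of $H$ is the sum of the ideal $\fh_R$ and the complexified Lie algebra of $K_H$. So $H_i(X)$ is the homology of the Chevalley--Eilenberg complex $(\bigwedge^\bullet\fh_R\otimes X)^{K_H}$.

The module $Q_\tau$ is free over $\cU(\fh_R)$ and over $\cZ_R$. For $X=Q_\tau$ the complex is thus a projective resolution, over $\cZ_R$, of
\[\bigl(\cU(\fg_R)/\fh_R\,\cU(\fg_R)\otimes\tau\bigr)^{K_H}.\]
The associated graded module is that of Lemma \ref{cofree}, so this module is free of rank $\dim\tau$. The resolution therefore stays exact after specializing $\cZ_R$ at $\mu$. \qed

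\begin{proposition}\label{countF}
If $X=X^\lambda$ is filtered of rank $r$, then $\dim H_0(H_F,\Lambda\overline X)=r$, and $H_i(H_F,\Lambda\overline X)=0$ for $i>0$.
\end{proposition}
\pf By Lemma \ref{std}, $\Lambda\overline X$ is a successive extension of $r$ standard modules. Apply Theorem \ref{chan}. \qed

For a family killed by a power of $\fm$, put
\[B_\C(X)=\Hom_H(X^\infty,\C)^*,\qquad B_F(X)=\Hom_{H_F}(\Lambda X,\C)^*.\]
These functors are right exact. Any such $X$ is a quotient of some $P_\tau/\fm^kP_\tau$, and $X$ is dense in $X^\infty$. By the two Propositions, the values are finite dimensional, $B_\C(X)$ is a quotient of $H_0(X)$, and $B_F(X)=H_0(H_F,\Lambda X)$.

\section{Reduction to codimension one}

We treat the complex and the $p$-adic case together, writing $B$ and $W$ without subscript. Let $X_*$ stand for $X^\infty$ or $\Lambda X$ respectively.

For a weight $\gamma$, put $a=\mu+\gamma$ and $b=\mu$. Let $S_\gamma$ be the set of pairs $(i,j)$ such that both $a_i+a'_j$ and $b_i+b'_j$ belong to $-\frac12-\Z_{\geq0}$. Put
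\[\ell_\gamma=\prod_{(i,j)\in S_\gamma}(t_i+t'_j),\qquad \ell=\prod_{i,j}(t_i+t'_j).\]
Let $L_\gamma(z,t)$ be the product of $L$-factors which Theorem \ref{RS} attaches to $I(a+t,b+t)$, or to the representation \eqref{LI} with these parameters. Its inverse is entire.

\begin{lemma}\label{poles}
In both cases, $L_\gamma(z,t)^{-1}$ is the product of $\prod_{(i,j)\in S_\gamma}(z+t_i+t'_j)$ and a function which is holomorphic and non zero at the origin.
\end{lemma}
\pf Put $x=z+t_i+t'_j+\frac12$. In the complex case the factor for $(i,j)$ is $\Gamma(x+c)$ up to a unit, where $c$ is whichever of $a_i+a'_j$ and $b_i+b'_j$ has the larger real part. These two numbers differ by an integer, and the assertion follows.

In the $p$-adic case $\rho^\vee$ contributes $1$. The factor for $(i,j)$ is the product of the terms
\[\bigl(1-\kappa^{-(x+b_i+a'_j+2N-e)}\bigr)^{-1}\]
over the integers $e$ with
\[0\leq e\leq\min(b_i-a_i+2N,\ a'_j-b'_j+2N).\]
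By $(*)$, such a term has a pole at the origin only for $e=b_i+a'_j+2N+\frac12$, and this number has positive real part. It is an integer in the stated range if and only if $a_i+a'_j+\frac12$ and $b_i+b'_j+\frac12$ are integers $\leq0$. The pole is then simple. \qed

Let $X$ be filtered. By Lemma \ref{split}, the action of $\cZ_L$ gives a decomposition $W(X)[\delta^{-1}]=\bigoplus_\gamma W(X)_\gamma$, where $W(X)_\gamma\simeq W(\gr_\gamma X)[\delta^{-1}]$. Define
\[\mathbb L(X)=W(X)[\ell^{-1}]\ \cap\ \bigoplus_\gamma\ell_\gamma^{-1}W(X)_\gamma\ \subset\ W(X)\otimes_R\Frac R.\]

\begin{proposition}\label{lattice}
On filtered families there is a natural $R$-linear map
\[\Psi_X:B(X)\longrightarrow W(X)\otimes_R\Frac R.\]
If $X$ has rank $r$ and $\dim B(\overline X)\leq r$, then $B(X)$ is free of rank $r$ and $\Psi_X$ is an isomorphism onto $\mathbb L(X)$.
\end{proposition}
\pf We first construct $\Psi_X$. Put $\widehat X=\varprojlim(X/\fm^kX)_*$. It maps onto each $(X/\fm^kX)_*$. Let $\mathcal O$ be the ring of entire functions of $z$. Let $\mathcal O_+\supset\mathcal O$ be the ring of functions holomorphic on some right half plane, two being identified if they agree on a smaller one.

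The zeta integrals of Theorem \ref{RS} converge for each $(X/\fm^kX)_*$ and are compatible with morphisms. Choosing a basis of $W(X)$, we get an $R$-linear map
\[\Psi(z,\cdot):\widehat X\longrightarrow\mathcal O_+[[t]]^r,\qquad \Psi(z,hv)=|\det h|^{-z}\,\Psi(z,v)\]
for $h$ in the diagonal subgroup.

For $X=\Delta_\gamma$ this is the Taylor expansion in $t$ of the zeta integral of a holomorphic family of induced representations. In the $p$-adic case we use \eqref{LI} with $A=R/\fm^k$ to see this. By Theorem \ref{RS}, $L_\gamma^{-1}\Psi$ has coefficients in $\mathcal O$. In the complex case their values depend continuously on $v$.

For general $X$, let $D(z,t)$ be the product of the $L_\gamma^{-1}$ over the weights $\gamma$ which occur. Applying naturality to $v\mapsto\beta\alpha v=\delta^ev$, we see that $\delta^eD\Psi$ has coefficients in $\mathcal O$. Multiplication by the homogeneous polynomial $\delta^e$ is injective on the polynomials of each degree, so it has a linear left inverse there. Hence each coefficient of $D\Psi$ is a fixed finite linear combination of coefficients of $\delta^eD\Psi$. So $D\Psi$ too has entire coefficients, continuous in $v$.

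Now evaluate $D\Psi$ at $z=0$. We obtain an $R$-linear invariant map $\widehat X\to W(X)$. Modulo $\fm^k$ it is a (continuous) invariant map from $(X/\fm^kX)_*$ to a finite dimensional space, so it factors through $B(X/\fm^kX)$. In the limit we get a map $B(X)\to W(X)$. By Lemma \ref{poles}, $D(0,t)$ is non zero and divides a power of $\ell$ in $R$. Dividing by it defines $\Psi_X$. The result does not change if $D$ is multiplied by further factors $L_\gamma^{-1}$, so $\Psi_X$ is natural in $X$.

Next we describe the image $M(X)$ of $\Psi_X$. By Lemma \ref{std} and Theorem \ref{RS}, the form $L_\gamma^{-1}\Psi$ on $\Delta_\gamma$ is non zero at $z=t=0$. With Lemma \ref{poles} this gives
\[M(\Delta_\gamma)=\ell_\gamma^{-1}W(\Delta_\gamma).\]
Lemma \ref{split} then yields
\begin{equation}\label{loc1}
M(X)[\delta^{-1}]=\bigoplus_\gamma\ell_\gamma^{-1}W(X)_\gamma.
\end{equation}
We also have
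\begin{equation}\label{loc2}
M(X)[\ell^{-1}]=W(X)[\ell^{-1}].
\end{equation}
Indeed, the left side is contained in the right side by construction, and equality holds for $\Delta_\gamma$. It follows in general by induction on the length of the filtration, because $B$ is right exact and $W$ is exact on short exact sequences of filtered families.

In particular $M(X)$ has rank $r$. Suppose now that $\dim B(\overline X)\leq r$. Then $B(X)$ is generated by $r$ elements and has a quotient of rank $r$. So it is free and $\Psi_X$ is injective. The elements $\ell$ and $\delta$ are coprime in the factorial ring $R$. As $M(X)$ is free,
\[M(X)=M(X)[\ell^{-1}]\cap M(X)[\delta^{-1}].\]
By \eqref{loc1} and \eqref{loc2} this is $\mathbb L(X)$. \qed

\section{End of the proof}

By Lemma \ref{proj} and Proposition \ref{countC}, the bound required in Proposition \ref{lattice} holds in the complex case for $P_\tau$. Since $\Psi$ and $\mathbb L$ respect the decomposition of a family under $\cZ_L$, the conclusion holds also for the summand $P^\lambda_\tau$. By Proposition \ref{countF} the bound holds in the $p$-adic case for $P^\lambda_\tau$.

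The isomorphism of Lemma \ref{whit} commutes with $R$ and $\cZ_L$, and the polynomials $\ell_\gamma$ are the same in the two cases. So it carries the complex lattice $\mathbb L(P^\lambda_\tau)$ onto the $p$-adic one. We obtain isomorphisms
\[B_\C(P^\lambda_\tau)\simeq B_F(P^\lambda_\tau),\]
compatible with all morphisms between these projective families. Both functors are right exact. Passing to cokernels in \eqref{pres} gives a natural isomorphism $B_\C\simeq B_F$ on $\cA$. Its dual is the first assertion of Theorem 2.

Next consider the surjection $H_0\to B_\C$. The $R$-module $H_0(P_\tau)$, defined as a limit, is generated by $\dim\tau$ elements by Proposition \ref{countC}. It maps onto $B_\C(P_\tau)$, which is free of that rank. So the map is bijective for $P_\tau$, hence by \eqref{pres} for every $X\in\cA$. Thus $H_0(X)\simeq H_0(H_F,\Lambda X)$ naturally on $\cA$.

Finally, $H_i(X)$ and $H_i(H_F,\Lambda X)$ are homological $\delta$-functors on $\cA$. Every object is a quotient of some $P^\lambda_\tau/\fm^kP^\lambda_\tau$, which is a successive extension of copies of $\overline{P^\lambda_\tau}$. By Propositions \ref{countC} and \ref{countF}, both functors vanish on it for $i>0$. Both $\delta$-functors are therefore universal, and the isomorphism in degree $0$ extends to all degrees. This proves Theorem 2. \qed

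\section{Appendix}

We state the three external results on which the proof rests.

The first combines the Borel--Casselman equivalence \cite{Bo} with Lusztig's reduction theorems \cite{Lu}; see \cite{BM} for the compatibility with induction. The sign of the generators $s_j$ has been chosen so that $S_l$ acts trivially on Steinberg modules.

\begin{theorem}\label{hecke}
Let $\Xi\subset\C$ be a finite union of cosets of $\Z$, such that $x-y\notin\frac{2\pi i}{\log\kappa}(\Z\setminus\{0\})$ for $x,y\in\Xi$. Then the following two categories are equivalent:
\begin{itemize}
\item finite dimensional $\HH_m$-modules on which the $y_j$ have eigenvalues in $\Xi$;
\item smooth representations of $GL(m,F)$ of finite length whose cuspidal support consists of characters $|\cdot|^x$ with $x\in\Xi$.
\end{itemize}
The same holds for products of such groups. The equivalence takes the module induced from $\bigotimes_c\epsilon[a_c,b_c]$ to $\St[a_1,b_1]\times\dots\times\St[a_d,b_d]$, and does so $A$-linearly when $a_c,b_c\in A$.
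\end{theorem}

For the second, let $k$ be $\C$ or $F$, with its normalized absolute value. Let $Y$ be a representation of finite length of $GL(d+1,k)\times GL(d,k)$. On the product of the upper unipotent subgroups take the usual generic character, built from an additive character $\psi$ on the first factor and from $\psi^{-1}$ on the second. Let $W(Y)$ be the dual of the space of (continuous) Whittaker functionals. For $v\in Y$ let $W_v(g)\in W(Y)$ be the image of $gv$. With $U_d$ the upper unipotent subgroup of the diagonal $GL(d,k)$, put
\[\Psi(z,v)=\int_{U_d\backslash GL(d,k)}W_v(h)\,|\det h|^z\,dh.\]
Given essentially square integrable representations $\sigma_i$ and $\sigma'_j$ of suitable sizes, put
\[Y_t=\Bigl(\prod_i\sigma_i|\det|^{t_i}\Bigr)\boxtimes\Bigl(\prod_j\sigma'_j|\det|^{t'_j}\Bigr),\qquad L(z,t)=\prod_{i,j}L\bigl(z+\tfrac12+t_i+t'_j,\ \sigma_i\times\sigma'_j\bigr).\]
We realize all the $Y_t$ on one space of functions on a maximal compact subgroup.

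\begin{theorem}\label{RS}
(i) The functor $W$ is exact. The space $W(Y_t)$ has dimension $1$, and Jacquet's integral is a non zero Whittaker functional on $Y_t$, entire in $t$.

(ii) The integral $\Psi(z,v)$ converges for $\re z$ large. For $Y_t$ the convergence is locally uniform in $t$, and $\Psi/L$ extends to an entire function of $(z,t)$. For $k=\C$ it depends continuously on $v$.

(iii) If $Y_0$ is standard, then $\Psi/L$ is a non zero linear form at $z=t=0$.

(iv) $L(s,\chi_{a,b})=2(2\pi)^{-s-c}\,\Gamma(s+c)$ with $c=\frac12(a+b+|a-b|)$. Further
\[L(s,\St[a,b]\times\St[a',b'])=\prod_{e=0}^{\min(b-a,\,b'-a')}\bigl(1-\kappa^{-(s+b+b'-e)}\bigr)^{-1},\]
and $L(s,\St[a,b]\times\rho)=1$ if $\rho$ is supercuspidal of degree at least $2$.
\end{theorem}

For (i) see \cite{BZ,CS} in the $p$-adic case and \cite{CHM}, \cite[Chapter 15]{Wa} in the complex case. The other parts are in \cite{JPSS} and \cite{J}. Joint holomorphy in (ii) follows from the statement for each fixed $t$ by Hartogs' lemma.

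The third result is the main theorem of \cite{C2}.

\begin{theorem}\label{chan}
Let $\pi$ and $\pi'$ be standard representations of $GL(m,F)$ and $GL(m-1,F)$. Then $\Ext^i_{GL(m-1,F)}(\pi,\pi'^\vee)$ has dimension $1$ for $i=0$ and vanishes for $i>0$.
\end{theorem}

\end{document}
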